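\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bG{{\mathbf G}}
\def\bH{{\mathbf H}}
\def\bI{{\mathbf I}}
\def\bL{{\mathbf L}}
\def\bS{{\mathbf S}}
\def\bT{{\mathbf T}}
\def\GG{{\mathcal G}}
\def\ZZ{{\mathcal Z}}
\def\fa{{\mathfrak a}}
\def\s{\sigma}
\def\e{\varepsilon}
\def\bs{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
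\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Isospectrality and Commensurability]
{The Symmetric Spaces Which Cover Non-Commensurable Isospectral
Arithmetic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Lubotzky, Samuels and Vishne \cite{LSV} found arbitrarily large
families of isospectral non-commensurable compact manifolds covered by
the symmetric spaces of $\PGL_d(\R)$ and $\PGL_d(\C)$, $d\geq 3$. We
show that such families exist for every symmetric space of non-compact
type whose absolute type is $A_n$ ($n\geq 2$), $D_{2n+1}$ or $E_6$.
This includes the complex hyperbolic spaces of dimension at least $2$
and the real hyperbolic spaces of dimension $4n+1$. For all other types
we prove that isospectral irreducible arithmetic manifolds are
commensurable, which in higher rank was known only under Schanuel's
conjecture.

The constructions come from a comparison of trace formulas, which also
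answers the question of \cite{LSV} on $p$-adic buildings. The converse
rests on the Pila--Wilkie counting theorem.
\end{abstract}

\maketitle

\section{Introduction}

Two compact Riemannian manifolds are \emph{isospectral} if their
Laplacians on functions have the same eigenvalues with the same
multiplicities, and \emph{commensurable} if they have isometric finite
covers. The locally symmetric isospectral manifolds of Vign\'eras
\cite{Vi} are commensurable. So are all those obtained by the method of
Sunada \cite{Su}, such as the examples of Spatzier \cite{Sp} and
McReynolds \cite{Mc}. For arithmetic hyperbolic manifolds of dimension
$2$ or $3$ this is unavoidable, by the work of Reid \cite{Re} and of
Chinburg, Hamilton, Long and Reid \cite{CHLR}. On the other hand,
Lubotzky, Samuels and Vishne \cite[Theorem~1]{LSV} used division
algebras and the Jacquet--Langlands correspondence to produce
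arbitrarily many isospectral non-commensurable compact quotients of the
symmetric spaces of $\PGL_d(\R)$ and $\PGL_d(\C)$, for $d\geq3$. This
raises the problem of deciding which symmetric spaces have such
quotients.

Let $X$ be a symmetric space of non-compact type, with the metric given
by the Killing form, and let $G$ be the identity component of
$\Isom(X)$. We call a manifold $\Gamma\bs X$ \emph{arithmetic} if
$\Gamma\cap G$ is an irreducible arithmetic lattice in $G$. For such a
manifold to exist, all the simple factors of $\Lie(G)\otimes\C$ must
have the same root system $\Phi$. When they do, we say that $X$ has
\emph{type} $\Phi$. Thus the real hyperbolic spaces $\HH^2$ and $\HH^3$
have type $A_1$, $\HH^{2n}$ has type $B_n$, and $\HH^{2n-1}$ has type
$D_n$ (with $D_3=A_3$). Complex hyperbolic $n$-space has type $A_n$. The
types whose Weyl group does not contain $-1$ are
\begin{equation}\label{types}
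A_n\ (n\geq 2),\qquad D_{2n+1}\ (n\geq 2),\qquad E_6 .
\end{equation}

The closest earlier results are those of Prasad and Rapinchuk
\cite{PR1}, for absolutely simple $G$. In the types \eqref{types} they
constructed non-commensurable manifolds whose closed geodesics have the
same lengths up to rational multiples, a property much weaker than
isospectrality. In the other types they proved that isospectral
arithmetic manifolds are commensurable (type $D_{2n}$ was completed in
\cite{PR2} and by Garibaldi \cite{Ga}). However, as soon as $X$ has rank
at least $2$, their proof assumes Schanuel's conjecture. Bhagwat,
Pisolkar and Rajan \cite{BPR} avoided the conjecture by making the
stronger assumption that the representations $L^2(\Gamma_i\bs G)$ are
isomorphic.

Our main result settles both directions, unconditionally.

\begin{Thm}\label{main}
Let $X$ be a symmetric space of type $\Phi$.

{\rm (a)} If $\Phi$ is in the list \eqref{types}, then for every $m$
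there are $m$ compact arithmetic manifolds covered by $X$ which are
isospectral (also on $p$-forms, for all $p$) and pairwise
non-commensurable.

{\rm (b)} If $\Phi$ is not in the list \eqref{types}, then any two
isospectral compact arithmetic manifolds covered by $X$ are
commensurable.
\end{Thm}

In particular there are isospectral non-commensurable closed real
hyperbolic manifolds in dimensions $5,9,13,\dots$, and complex
hyperbolic ones in every complex dimension $\geq2$. As far as we know,
these are the first examples of rank one.

By the arithmeticity theorems \cite{Ma,Co,GS}, an irreducible $X$ with a
non-arithmetic compact quotient is a real or complex hyperbolic space.
So the word `arithmetic' can nearly always be dropped.

\begin{Cor}\label{maincor}
Let $X$ be an irreducible symmetric space of non-compact type, other
than $\HH^n$ with $n\not\equiv1\pmod 4$. Then $X$ covers two isospectral
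non-commensurable compact manifolds if and only if its type is in the
list \eqref{types}.
\end{Cor}

For irreducible $X$, the one case we do not decide is that of
non-arithmetic real hyperbolic manifolds of dimension
$n\not\equiv1\pmod 4$. It includes non-arithmetic Riemann surfaces.

\medskip

We turn to the methods, beginning with part (a). Let $k$ be a number
field, with ring of ad\`eles $\A$. For a finite set of places $\Sigma$
we write $\A=k_\Sigma\times\A^\Sigma$, where
$k_\Sigma=\prod_{v\in\Sigma}k_v$. Let $\bG^*$ be a quasi-split adjoint
absolutely simple $k$-group of one of the types \eqref{types}. A class
$\xi\in H^1(k,\bG^*)$ defines an inner form $\bG_\xi$. By the Hasse
principle for adjoint groups \cite[Theorem~6.22]{PlR}, $\xi$ is
determined by its localizations $\xi_v$. For finite $v$, Kneser's theorem
\cite[Chapter~6]{PlR} identifies $H^1(k_v,\bG^*)$ with the abelian group
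$H^2(k_v,Z)$, where $Z$ is the center of the simply connected cover.
(For $\PGL_d$, the $\xi_v$ are the local invariants of a central simple
algebra.)

We call a compact open subgroup $U=\prod_{v\notin\Sigma}U_v$ of
$\bG_\xi(\A^\Sigma)$ \emph{neat} if for some place $u\notin\Sigma$, over
a prime $p$, the group $\Ad U_u$ preserves a lattice in the Lie algebra
and acts trivially on it modulo $p^2$. The following result takes the
place of the Jacquet--Langlands correspondence.

\begin{Thm}\label{basic}
Assume that $\bG_1=\bG_\xi$ is compact at some real place of $k$, and
let $S$ be a finite set of finite places. Then there is a class
$\xi^S\in H^1(k,\bG^*)$ with $\xi^S_v=-\xi_v$ for $v\in S$ and
$\xi^S_v=\xi_v$ for $v\notin S$.

Put $\bG_2=\bG_{\xi^S}$. There are $k_v$-isomorphisms
$\phi_v:\bG_1\to\bG_2$, which combine to an isomorphism
$\phi:\bG_1(\A)\to\bG_2(\A)$, with the following property. If $\Sigma$ is
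a finite set of places, disjoint from $S$ and containing the archimedean
places, and $U\subset\bG_1(\A^\Sigma)$ is neat, then
$$L^2(\bG_1(k)\bs\bG_1(\A))^{U}\ \cong\
L^2(\bG_2(k)\bs\bG_2(\A))^{\phi(U)}$$
as representations of $\bG_1(k_\Sigma)\cong\bG_2(k_\Sigma)$.
\end{Thm}

Locally isomorphic forms of this kind are due to Prasad and Rapinchuk
\cite[\S9]{PR1}, who showed that they can be made to share their maximal
tori. Rajan \cite{Ra} suggested that the comparison in \cite{LSV} should
extend to other inner forms. To obtain equal spectra one has to match
conjugacy classes together with their multiplicities. We do this in
Section~\ref{sec:basic} by using, at the places of $S$, the
\emph{anti}-isomorphism $g\mapsto\phi_v(g)^{-1}$, which still carries
$U_v$ to $\phi_v(U_v)$. The compact place forces the global obstruction
to lie in a group of exponent $2$, where a change of sign has no effect.
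Theorem~\ref{main}(a) is deduced from Theorem~\ref{basic} in
Sections~\ref{sec:iso} and~\ref{sec:nonc}.

For part (b), let $L(M)$ be the set of lengths of closed geodesics in
$M$, primitive or not, without multiplicities. Isospectral compact
locally symmetric manifolds of non-positive curvature have the same set
$L(M)$ \cite[Theorem~10.1]{PR1}. Every arithmetic manifold is defined by
an adjoint absolutely simple group over a number field. Hence
Theorem~\ref{main}(b) follows from the next statement, in which the
manifolds need not be compact or have the same universal cover.

\begin{Thm}\label{lengths}
For $i=1,2$, let $M_i$ be an arithmetic manifold defined by the group
$\bG_i$ over the number field $k_i$. Assume that $L(M_1)=L(M_2)$. Then
$k_1$ and $k_2$ can be identified so that the following hold.

{\rm 1.} The groups $\bG_1$ and $\bG_2$ are inner forms of each other, or
else their types are $B_n$ and $C_n$.

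{\rm 2.} They have the same rank over every completion.

{\rm 3.} If they have the same type, and it is not in the list
\eqref{types}, then they are isomorphic, and $M_1$ and $M_2$ are
commensurable.
\end{Thm}

In higher rank, an equality of two lengths is a quadratic relation among
logarithms of algebraic numbers. Schanuel's conjecture is used in
\cite{PR1} to derive a linear relation from one such equality. We use
instead that there are exponentially many equalities, and apply the
counting theorem of Pila and Wilkie, following the strategy of Pila and
Zannier \cite{PZ}. Once a linear relation is found, the argument is an
adaptation of the one in \cite{PR1}. This is carried out in
Section~\ref{sec:lengths}. It does not apply under the weaker assumption
$\Q\cdot L(M_1)=\Q\cdot L(M_2)$ studied in \cite{PR1}, which gives no
control of heights.

\section{Isospectrality}\label{sec:iso}

The construction works over all local fields of characteristic zero, and
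we state it in this generality.

\begin{Thm}\label{general}
For $j=1,\dots,r$, let $F_j$ be a local field of characteristic zero and
$\bL_j$ an isotropic adjoint absolutely simple $F_j$-group. Assume that
the $\bL_j$ all have the same type, which is in the list \eqref{types},
and put $\GG=\prod_j\bL_j(F_j)$. Then for every $m$ there are torsion
free cocompact irreducible arithmetic lattices
$\Gamma_1,\dots,\Gamma_m$ in $\GG$ such that

{\rm 1.} the $\GG$-representations $L^2(\Gamma_i\bs\GG)$ are all
isomorphic;

{\rm 2.} for $i\neq i'$, no continuous automorphism of $\GG$ takes
$\Gamma_i$ to a group commensurable with $\Gamma_{i'}$.
\end{Thm}

This implies Theorem~\ref{main}(a). Indeed, $X=\GG/K$ for such a group
$\GG$, with archimedean $F_j$ and $K$ maximal compact. By the first
property the manifolds $\Gamma_i\bs X$ are isospectral on forms of every
degree (see \cite[Proposition~2]{LSV}). By the second they are not
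commensurable, since $\GG$ is normal in $\Isom(X)=\Aut(\Lie\GG)$.

Similarly, for non-archimedean $F$ and $d\geq3$, the automorphisms of the
building of $\PGL_d(F)$ come from continuous automorphisms of the group
(a theorem of Tits, see \cite[Section~3]{LSV}). We therefore get a
positive answer to \cite[Question~5]{LSV}.

\begin{Cor}
Let $F$ be a finite extension of $\Q_p$ and $d\geq3$. The Bruhat--Tits
building of $\PGL_d(F)$ has arbitrarily large finite families of
isospectral, pairwise non-commensurable quotients by torsion free
cocompact arithmetic lattices.
\end{Cor}

To prove Theorem~\ref{general}, choose a number field $k$ with distinct
places $v_1,\dots,v_r$ such that $k_{v_j}\cong F_j$, all the other
archimedean places are real, and there is at least one of those. Such a
field exists. For each of the relevant places $p\leq\infty$ of $\Q$,
always including $\infty$, multiply the product of the $F_j$ lying over
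$p$ by at least one copy of $\Q_p$, so as to get \'etale algebras of a
common dimension. Then approximate their defining polynomials by a
rational polynomial which is Eisenstein at some further prime, and apply
Krasner's lemma. Let $\Sigma$ consist of the $v_j$ and the archimedean
places.

Take $t$ with $2^t\geq 2m[k:\Q]$, and a set $S_0$ of $t$ finite places
outside $\Sigma$. For the split adjoint group of type $A_n$, $D_{2n+1}$
or $E_6$ over a $p$-adic field, the first cohomology is cyclic of order
$n+1$, $4$ or $3$, respectively. So it has an element of order at least
$3$. By a theorem of Borel and Harder \cite[Theorem~B]{BH}, the forms of
an adjoint absolutely simple group over $k$ can be prescribed freely at
finitely many places. Hence there is a $k$-group $\bG_\xi$ which is
isomorphic to $\bL_j$ at $v_j$, is compact at the other archimedean
places, and has $\xi_v\neq-\xi_v$ for all $v\in S_0$.

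For $S\subseteq S_0$ put $\bG_S=\bG_{\xi^S}$. The $2^t$ classes $\xi^S$
are distinct. We identify all the groups $\bG_S(\A)$ with $\bG_\xi(\A)$
by the isomorphisms of Theorem~\ref{basic}. Thus
$\bG_S(k_\Sigma)=\GG\times C$, with $C$ compact.

\begin{Lem}\label{classone}
There is a neat subgroup $U\subset\bG_\xi(\A^\Sigma)$ such that
$\bG_S(\A^\Sigma)=\bG_S(k)U$ for every $S\subseteq S_0$.
\end{Lem}

\begin{proof}
Let $\bG$ be one of the $\bG_S$, let $\tilde\bG$ be its simply connected
cover, and let $J$ be the image of $\tilde\bG(\A^\Sigma)$ in
$\bG(\A^\Sigma)$. The commutator map of $\bG$ factors through
$\tilde\bG$, so $J$ contains all commutators. Since $\GG$ is not compact,
strong approximation \cite[Theorem~7.12]{PlR} gives $\bG(k)V=\bG(k)JV$
for every compact open subgroup $V$ of $\bG(\A^\Sigma)$. Therefore
$\bG(k)V$ is an open subgroup containing $J$. It has finite index,
because $\bG(k)\bs\bG(\A)$ is compact.

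Start with any $U^0=\prod U_v^0$ which is neat at a place $u$. By weak
approximation \cite[Theorem~7.8]{PlR}, the cosets of $\bG(k)U^0$ have
representatives with trivial component at $u$. So there is a finite set
$R$ of places outside $\Sigma\cup\{u\}$ such that
$$\bG(\A^\Sigma)=\bG(k)\,U^0\prod_{v\in R}\bG(k_v),$$
and we may take the same $R$ for all $S$. For $v\notin R$ put
$U_v=U_v^0$. For $v\in R$ let $U_v$ be the full stabilizer in $\bG(k_v)$
of a chamber of the Bruhat--Tits building (the whole group, if it is
compact). This is a compact open subgroup, and $U=\prod U_v$ is still
neat. As $\tilde\bG(k_v)$ is transitive on chambers, $\bG(k_v)\subset JU$
for $v\in R$. Hence the group $\bG(k)U$ contains $\bG(k_v)$ for $v\in R$.
It then contains $U^0$ as well, and is all of $\bG(\A^\Sigma)$.
\end{proof}

Fix such a $U$, and let $\Gamma_S=\bG_S(k)\cap U$. The group $\bG_S$ is
anisotropic, so $\Gamma_S$ projects isomorphically to a cocompact
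irreducible arithmetic lattice in $\GG$. It is torsion free since $U$ is
neat.

\begin{Prop}\label{repeq}
The $\GG$-representations $L^2(\Gamma_S\bs\GG)$, for $S\subseteq S_0$,
are all isomorphic.
\end{Prop}

\begin{proof}
By the lemma, $\bG_S(k)\bs\bG_S(\A)/U=\Gamma_S\bs(\GG\times C)$. Apply
Theorem~\ref{basic} and take $C$-invariant vectors.
\end{proof}

\section{Non-commensurability}\label{sec:nonc}

It remains to show that the lattices $\Gamma_S$ fall into many
commensurability classes. We use a standard criterion, which can be
compared with \cite[Section~3]{LSV} and \cite[Proposition~2.5]{PR1}.

\begin{Prop}\label{noncomm}
If a continuous automorphism $\alpha$ of $\GG$ takes $\Gamma_S$ to a
group commensurable with $\Gamma_{S'}$, then $\bG_{S'}$ is $k$-isomorphic
to ${}^\s\bG_S$ for some $\s\in\Aut(k)$.
\end{Prop}

\begin{proof}
The subgroup of $\bL_j(F_j)$ generated by the unipotent elements is
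simple, and has trivial centralizer in $\bL_j(F_j)$. So these $r$
subgroups are the minimal normal subgroups of $\GG$, and each factor of
$\GG$ is the centralizer of all but one of them. Hence $\alpha$ permutes
the factors; say it maps $\bL_1(F_1)$ onto $\bL_j(F_j)$. By the theorem of
Borel and Tits \cite[\S8]{BT}, this map is given by a field isomorphism
$\s:F_1\to F_j$ followed by an $F_j$-isomorphism
$\beta:{}^\s\bL_1\to\bL_j$. In particular
$\tr\Ad\alpha(g)=\s(\tr\Ad g)$ for $g\in\bL_1(F_1)$.

The adjoint traces of any finite index subgroup of $\Gamma_S$ or
$\Gamma_{S'}$ generate $k$ \cite[Lemma~2.6]{PR1}. Thus $\s$ maps
$k\subset F_1$ onto $k\subset F_j$. Now $\beta$ takes a Zariski dense
subgroup of ${}^\s\bG_S(k)$ into $\bG_{S'}(k)$, so it is defined over
$k$.
\end{proof}

We can now complete the proof of Theorem~\ref{general}. In the types
\eqref{types} the group of outer automorphisms has order $2$, so at most
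two classes in $H^1(k,\bG^*)$ define the same $k$-group. By
Proposition~\ref{noncomm}, each $\Gamma_S$ is commensurable, up to
automorphisms of $\GG$, with at most $2[k:\Q]$ of the $2^t$ lattices
$\Gamma_{S'}$. By the choice of $t$, we can select $m$ of them from
different classes. Proposition~\ref{repeq} applies to these.

\section{Proof of Theorem \ref{basic}}\label{sec:basic}

Fix a Galois-stable pinning of $\bG^*$, and let $(e,h,f)$ be the
associated principal $\mathfrak{sl}_2$-triple, where $e$ is the sum of
the simple root vectors. Let $\mathcal K=e+\ker(\operatorname{ad}f)$. By
Kostant's theorem \cite{Kos}, the invariant polynomials separate the
points of $\mathcal K$, and every regular adjoint orbit over $\bar k$
meets $\mathcal K$ exactly once.

Let $w_0$ be the longest element of the Weyl group, $\theta_0$ the pinned
automorphism inducing $-w_0$, and $\rho^\vee$ half the sum of the
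positive coroots. Since $\bG^*$ is adjoint, $\rho^\vee$ is a cocharacter,
and
$$\theta=\Int(\rho^\vee(-1))\circ\theta_0$$
is an involution of $\bG^*$ defined over $k$. It is a form of the
Chevalley involution.

\begin{Lem}\label{kostant}
If $Y\in\mathcal K$ is regular semisimple, then $\theta$ acts by
inversion on the maximal torus $\bT^*$ which centralizes $Y$.
\end{Lem}

\begin{proof}
The linear map $-d\theta$ fixes $e$ and $f$, so it preserves
$\mathcal K$. It acts as $w_0$ on the Cartan subalgebra of the pinning,
so it fixes every invariant polynomial. Hence it fixes $\mathcal K$
pointwise. Thus $d\theta(Y)=-Y$, and $\theta$ normalizes $\bT^*$. The
outer class of $\theta$ is that of $-1$, so $-d\theta$ acts on
$\Lie\bT^*$ as an element of the Weyl group. This element fixes the
regular vector $Y$, and is therefore trivial.
\end{proof}

In particular $\theta$ inverts the center $Z$ of the simply connected
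cover, and acts as $-1$ on $H^1(k_v,\bG^*)$ for finite $v$. We put
$$(\theta_v,\e_v)=(\theta,-1)\ \text{ for } v\in S,\qquad
(\theta_v,\e_v)=(\mathrm{id},1)\ \text{ for } v\notin S .$$

The group $\bG_1$ comes with a $\bar k$-isomorphism
$\psi_1:\bG^*\to\bG_1$ such that
$\psi_1^{-1}\s(\psi_1)=\Int(z_{1,\s})$ for $\s\in\Gal(\bar k/k)$, where
the cocycle $z_1$ represents $\xi$. Changing $\psi_1$ by an inner
automorphism amounts to replacing $z_1$ by a cohomologous cocycle.

\begin{Lem}\label{torus}
Let $\bT$ be a maximal $k$-torus of $\bG_1$. After changing $\psi_1$ by
an inner automorphism, $\bT^*=\psi_1^{-1}(\bT)$ is a $k$-torus on which
$\theta$ acts by inversion, and $z_1$ has values in $\bT^*$. Moreover,
there is a cocycle $z_2$ of $\Gal(\bar k/k)$ with values in $\bT^*$ such
that
\begin{equation}\label{signs}
[z_2]_v=\e_v[z_1]_v\quad\text{in }H^1(k_v,\bT^*),\quad\text{for every }v.
\end{equation}
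\end{Lem}

\begin{proof}
Take a regular $k$-rational element $Y_1\in\Lie\bT$. The orbit of
$d\psi_1^{-1}(Y_1)$ is Galois-stable, so the unique point $Y$ at which it
meets $\mathcal K$ is $k$-rational. Change $\psi_1$ so that
$d\psi_1(Y)=Y_1$. Then $\bT^*$ is the centralizer of $Y$. As $Y$ and
$Y_1$ are both rational, every $z_{1,\s}$ centralizes $Y$. Together with
Lemma~\ref{kostant}, this proves the first assertion.

Let $\Lambda$ be the character lattice of $\bT^*$. Tate--Nakayama duality
\cite[\S6.3]{PlR} gives an exact sequence
$$H^1(k,\bT^*)\longrightarrow\bigoplus_vH^1(k_v,\bT^*)\longrightarrow
\operatorname{Hom}(H^1(\Delta,\Lambda),\Q/\Z),$$
where $\Delta\subset\Aut(\Lambda)$ is the Galois group of the splitting
field. Since $z_1$ has values in $\bT^*$, the map
$\psi_1:\bT^*\to\bT$ is defined over $k$. So $\bT^*$ is compact at a real
place, and the corresponding complex conjugation is the element
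$-1\in\Delta$. A central element of $\Delta$ acts trivially on
cohomology, whence $H^1(\Delta,\Lambda)$ is killed by $2$. The family
$(\e_v[z_1]_v)_v$ differs from the global family $([z_1]_v)_v$ by twice
an element of the middle group. By exactness it is global as well.
\end{proof}

By \eqref{signs}, the class of $z_2$ in $H^1(k_v,\bG^*)$ is
$\theta_v(\xi_v)$. This proves that $\xi^S$ exists. By the Hasse
principle, $z_2$ represents $\xi^S$ whichever torus $\bT$ was used.

Let $\psi_2:\bG^*\to\bG_2$ be an inner twist with class $\xi^S$. Call a
$k_v$-isomorphism $\phi_v:\bG_1\to\bG_2$ \emph{admissible} if
$\psi_2^{-1}\phi_v\psi_1$ is the product of an inner automorphism and
$\theta_v$. This notion is not affected if the $\psi_i$ are changed by
inner automorphisms. Admissible isomorphisms exist because
$\xi^S_v=\theta_v(\xi_v)$. As $\bG_2$ is adjoint, any two of them differ
by conjugation by an element of $\bG_2(k_v)$. For $v\notin S$ they are
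the $k_v$-points of a fixed $\bG_2$-torsor over $k$, which has integral
points at almost all $v$, by Lang's theorem and Hensel's lemma. We choose
an admissible $\phi_v$ for each $v$, integral almost everywhere. This
defines the isomorphism $\phi:\bG_1(\A)\to\bG_2(\A)$.

Both groups are compact at a real place, so all their rational elements
are semisimple. Call $\gamma\in\bG_i(k)$ \emph{neat} if the eigenvalues
of $\Ad\gamma$ generate a torsion free group. This holds if $\gamma$ is
conjugate in $\bG_i(\A^\Sigma)$ into a neat subgroup. For neat $\gamma$
the Zariski closure of $\langle\gamma\rangle$ is a torus, so the
centralizer $\bI_\gamma$ is a connected reductive group. Say that two
elements of $\bG_i(k)$ are \emph{equivalent} if they are conjugate in
$\bG_i(k_v)$ for every $v$, and let $\mathcal C_i$ be the set of
equivalence classes of neat elements.

\begin{Prop}\label{match}
There is a bijection $\mathcal C_1\to\mathcal C_2$,
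$\gamma_1\mapsto\gamma_2$, characterized by the condition
\begin{equation}\label{matching}
\gamma_2\text{ is conjugate to }\phi_v(\gamma_1)^{\e_v}
\text{ in }\bG_2(k_v),\quad\text{for every }v.
\end{equation}
The centralizers of $\gamma_1$ and $\gamma_2$ are inner forms of each
other.
\end{Prop}

\begin{proof}
Apply Lemma~\ref{torus} to a maximal $k$-torus $\bT$ containing
$\gamma_1$. Since $z_2$ represents $\xi^S$, we can change $\psi_2$ by an
inner automorphism so that $\psi_2^{-1}\s(\psi_2)=\Int(z_{2,\s})$. Put
$\eta=\psi_2\psi_1^{-1}$. Then each $\eta^{-1}\s(\eta)$ is conjugation by
an element of $\bT$. Hence $\gamma_2=\eta(\gamma_1)$ is $k$-rational and
neat, and $\eta$ restricts to an inner twist
$\bI_{\gamma_1}\to\bI_{\gamma_2}$.

Fix $v$. By \eqref{signs} there is $x\in\bT^*(\bar k_v)$ with
$z_{2,\s}=x\,\theta_v(z_{1,\s})\,\s(x)^{-1}$ for all
$\s\in\Gal(\bar k_v/k_v)$. Let
$\phi'_v=\psi_2\circ\Int(x)\circ\theta_v\circ\psi_1^{-1}$. Then
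$$\s(\phi'_v)=\psi_2\circ
\Int\bigl(z_{2,\s}\,\s(x)\,\theta_v(z_{1,\s})^{-1}\bigr)
\circ\theta_v\circ\psi_1^{-1}=\phi'_v .$$
So $\phi'_v$ is admissible, and differs from $\phi_v$ by conjugation by
an element of $\bG_2(k_v)$. As $\theta$ inverts $\bT^*$, we have
$\phi'_v(\gamma_1)=\gamma_2^{\e_v}$. This proves \eqref{matching}.

Under \eqref{matching}, each of the two equivalence classes determines
the other. The same argument, with the groups interchanged and $\phi$
replaced by $\phi^{-1}$, shows that the map is onto.
\end{proof}

We now compare the trace formulas, grouping the terms as in Kottwitz
\cite[\S9]{Ko2}. All ad\`elic groups carry their Tamagawa measures. For a
connected reductive anisotropic $k$-group $\bI$, let
$\tau(\bI)=\vol(\bI(k)\bs\bI(\A))$, and let $\ker^1(k,\bI)$ be the finite
set of locally trivial classes in $H^1(k,\bI)$. We need two facts about
an inner form $\bI'$ of $\bI$.

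First, $\tau(\bI')=\tau(\bI)$ by \cite{Ko3}, and
$|\ker^1(k,\bI')|=|\ker^1(k,\bI)|$ by \cite[\S4]{Ko1}. (No factor of type
$E_8$ occurs in our groups.)

Second, the Tamagawa measure of $\bI(\A)$ is the product of the local
measures $|\omega|_v$ attached to a rational invariant form $\omega$ of
top degree, normalized by constants which depend only on the dimension
and on the Galois module of characters of $\bI$. An inner twist carries
$\omega$ to a rational form on $\bI'$, and leaves the constants
unchanged. Any automorphism of a connected reductive group multiplies
$\omega$ by $\pm1$, since it preserves the Killing form of the derived
group and the cocharacter lattice of the center. So, with these choices,
\emph{every} $k_v$-isomorphism $\bI\to\bI'$ preserves the local measures.

Let $f_\Sigma\in C_c^\infty(\bG_1(k_\Sigma))$, and put
$f_1=f_\Sigma\otimes 1_U$ and $f_2=f_1\circ\phi^{-1}$. The quotient
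$\bG_i(k)\bs\bG_i(\A)$ is compact, so the trace of $f_i$ on its $L^2$
space is $\sum_\gamma\tau(\bI_\gamma)O_\gamma(f_i)$. Here
$$O_\gamma(f_i)=\int_{\bI_\gamma(\A)\bs\bG_i(\A)}f_i(g^{-1}\gamma g)\,dg,$$
and $\gamma$ runs over the conjugacy classes of neat elements of
$\bG_i(k)$, as no other class contributes. The integral is a product of
local orbital integrals, one over $k_\Sigma$ and one for each
$v\notin\Sigma$.

Equivalent elements are conjugate over $\bar k$, so their centralizers
are inner forms of each other. By the two facts, they contribute equally.
The rational classes in the $\bar k$-conjugacy class of $\gamma$
correspond to the kernel of $H^1(k,\bI_\gamma)\to H^1(k,\bG_i)$, and
those equivalent to $\gamma$ correspond to the locally trivial elements
of this kernel. By the Hasse principle for $\bG_i$, the kernel contains
all of $\ker^1(k,\bI_\gamma)$. The trace of $f_i$ is therefore
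\begin{equation}\label{trace}
\sum_{\gamma\in\mathcal C_i}|\ker^1(k,\bI_\gamma)|\,
\tau(\bI_\gamma)\,O_\gamma(f_i).
\end{equation}

Let $\gamma_1$ and $\gamma_2$ correspond under Proposition~\ref{match}.
By the first fact they have the same coefficient in \eqref{trace}. By
\eqref{matching} and the second fact, the local orbital integral of $f_2$
at $\gamma_2$ is that of $f_1$ at $\gamma_1^{\e_v}$. The sign is $-1$
only for $v\in S$. There the local component of $f_1$ is the
characteristic function of a group, which is invariant under
$g\mapsto g^{-1}$. Hence $O_{\gamma_2}(f_2)=O_{\gamma_1}(f_1)$, and the
two traces are equal.

Since $U$ and $\phi(U)$ have the same volume, every $f_\Sigma$ has the
same trace on the two spaces in Theorem~\ref{basic}. Both are discrete
sums of irreducible unitary representations with finite multiplicities.
By linear independence of characters \cite[Lemma~16.1.1]{JL}, they are
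isomorphic. \qed

\section{Proof of Theorem \ref{lengths}}\label{sec:lengths}

This section is independent of the previous three. We omit the index $i$
in statements which apply to both manifolds.

Let $\bH=\Res_{k/\Q}\bG$. The identity component of $\bH(\R)$ is the
product of $G$ and a compact group. Choose a finite index subgroup
$\Gamma$ of $\pi_1(M)$ which is the isomorphic image in $G$ of an
arithmetic subgroup of $\bH(\Q)\cap\bH(\R)^0$, and identify the two. Let
$\fa\subset\Lie G$ be a Cartan subspace. We use the simple restricted
roots $\beta_1,\dots,\beta_r$ as coordinates on $\fa$. In these
coordinates the Killing form is a positive definite quadratic form $Q$
with integer coefficients, and we write $\|y\|^2=Q(y)$.

For $g\in G$, let $\lambda(g)$ be the Jordan projection: the point of the
closed positive chamber of $\fa$ whose exponential is conjugate to the
hyperbolic part of $g$. We call $g$ \emph{loxodromic} if $\lambda(g)$ is
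in the open chamber. The lengths of the closed geodesics of
$\Gamma\bs X$ are the non-zero numbers $\|\lambda(\gamma)\|$, for
semisimple $\gamma\in\Gamma$ (see \cite[\S8]{PR1}). Let $N\geq1$ be an
integer such that $\Gamma_i$ contains all the $N$-th powers in
$\pi_1(M_i)$, for $i=1,2$. Since $L(M_1)=L(M_2)$, for every semisimple
$\gamma_1\in\Gamma_1$ there is a semisimple $\gamma_2\in\Gamma_2$ with
\begin{equation}\label{equal}
N^2Q_1(\lambda(\gamma_1))=Q_2(\lambda(\gamma_2)).
\end{equation}
The same holds with the indices interchanged.

Fix a finite Galois extension $E$ of $\Q$, inside $\bar\Q\subset\C$,
which splits $\bH_1$ and $\bH_2$. Fix also a finite set $P$ of primes
outside which both groups are quasi-split. For every maximal $\Q$-torus
$\bS$ of $\bH$, the group $\Gal(\bar\Q/E)$ acts on the character lattice
$\widehat\bS$ through the Weyl group $W(\bH)$. Call $\gamma\in\Gamma$
\emph{generic} if it is regular semisimple and the maximal torus $\bS$
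containing it satisfies:
\begin{itemize}
\item[(i)] $\rk_{\Q_p}\bS=\rk_{\Q_p}\bH$ for every $p\in P$;
\item[(ii)] the image of $\Gal(\bar\Q/E)$ in $\Aut(\widehat\bS)$ is all
of $W(\bH)$.
\end{itemize}
The following construction is that of Prasad and Rapinchuk (cf.\
\cite[\S3]{PR1}).

\begin{Lem}\label{generic}
Some coset $g\Gamma'$ of a finite index subgroup $\Gamma'\leq\Gamma$
consists of generic elements.
\end{Lem}

\begin{proof}
For $p\in P$, choose a maximal $\Q_p$-torus $\bS_p$ of $\bH$ containing a
maximal split torus. To the conjugacy classes of $W(\bH)$ assign distinct
primes $p\notin P$ which split completely in $E$. For such $p$ the group
$\bH$ is split over $\Q_p$, and we choose an unramified maximal torus
$\bS_p$ on which Frobenius acts by an element of the assigned class.

For each of these finitely many primes, the set $\Omega_p$ of
$\bH(\Q_p)$-conjugates of regular elements of $\bS_p(\Q_p)$ is open, and
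has $1$ in its closure. By strong approximation, the closure of $\Gamma$
in $\prod_p\bH(\Q_p)$ is a compact open subgroup. So $\prod_p\Omega_p$
contains a coset $g\Gamma'$ of a finite index subgroup of $\Gamma$. Its
elements satisfy (i). They satisfy (ii) because a subgroup of a finite
group which meets every conjugacy class is the whole group.
\end{proof}

Next we show that this coset has many Jordan projections. The use of
mixing to produce lattice elements goes back to Margulis.

\begin{Lem}\label{many}
There are $c,\delta>0$ such that, for all large $R$, the set
$$\{\lambda(\gamma):\ \gamma\in g\Gamma'\text{ loxodromic},\
\|\lambda(\gamma)\|\leq R\}$$
has at least $ce^{\delta R}$ elements.
\end{Lem}

\begin{proof}
Fix a unit vector $y_0$ in the open chamber, and let $a_t=\exp(ty_0)$.
Since $\Gamma'$ is an irreducible lattice and $G$ has no compact factors,
$G/\Gamma'$ has a strong spectral gap (see \cite{KS} and the references
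there). Hence the flow is exponentially mixing \cite[\S3]{KM}: there are
$\kappa>0$ and a Sobolev norm $\|\cdot\|_s$ such that, for the invariant
probability measure, $f_1,f_2\in C_c^\infty(G/\Gamma')$ and $t\geq0$,
$$\int f_1(x)f_2(a_tx)\,dx=\int f_1\int f_2
+O\bigl(e^{-\kappa t}\|f_1\|_s\|f_2\|_s\bigr).$$
Let $B_\e$ be the $\e$-ball around $1\in G$. Take non-negative $f_1$ and
$f_2$ of integral $1$, supported in the images of $B_\e$ and $B_\e g$,
with Sobolev norms $O(\e^{-b})$ for a constant $b>0$. Fix
$0<\delta<\kappa/2b$ and put $\e=e^{-\delta t}$. For large $t$ the left
side is positive. So there are $x_1,x_2\in B_\e$ with
$$\gamma_t=x_2^{-1}a_tx_1\in g\Gamma' .$$

We claim that $\lambda(\gamma_t)=ty_0+O(\e)$. Let $\rho$ be an
irreducible finite-dimensional representation of $G$ with highest
restricted weight $\mu$. The spectral radius of $\rho(x)$ is
$e^{\mu(\lambda(x))}$. For a suitable inner product, independent of $t$,
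the operator $e^{-t\mu(y_0)}\rho(a_t)$ is self-adjoint of norm $1$, and
$e^{-t\mu(y_0)}\rho(\gamma_t)$ differs from it by $O(\e)$. A perturbation
of size $O(\e)$ moves the spectrum of a self-adjoint operator, on a space
of fixed dimension, by $O(\e)$ in the Hausdorff distance. Thus
$\mu(\lambda(\gamma_t))=t\mu(y_0)+O(\e)$. Finitely many weights $\mu$
span the dual of $\fa$, and the claim follows.

In particular $\gamma_t$ is loxodromic for large $t$. Now let $t$ run
over points of $[R-2,R-1]$ which are spaced $Ce^{-\delta R}$ apart, with
$C$ a large constant. The vectors $\lambda(\gamma_t)$ are then distinct,
and of norm at most $R$.
\end{proof}

For $\ZZ\subset\R^n$, let $\ZZ^{\mathrm{alg}}$ be the union of the
connected semialgebraic subsets of $\ZZ$ of positive dimension. We use
the theorem of Pila and Wilkie \cite{PW} in the following form, due to
Pila \cite[Theorem~1.6]{Pi}. It applies to the real exponential field,
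which is o-minimal by Wilkie \cite{Wi}.

\begin{Thm}[Pila--Wilkie, Pila]\label{pw}
Let $\ZZ\subset\R^n$ be definable in the real exponential field,
$D\geq1$ and $\e>0$. The number of points of
$\ZZ\setminus\ZZ^{\mathrm{alg}}$ whose coordinates are algebraic numbers
of degree at most $D$ and multiplicative height at most $T$ is
$O_{\ZZ,D,\e}(T^\e)$.
\end{Thm}

The next lemma controls the algebraic part in our situation. It could be
deduced from Ax's theorem \cite{Ax}, but a monodromy argument is enough.
Logarithms of vectors are taken coordinatewise.

\begin{Lem}\label{monodromy}
Let $q$ be a quadratic form on $\R^n$, with bilinear form $B$, and let
$$\ZZ=\{x\in\R_{>0}^n:\ q(\log x)=0\}.$$
If $z\in\ZZ^{\mathrm{alg}}$, then there is a non-zero $\nu\in\Z^n$ with
$q(\nu)=0$ and $B(\log z,\nu)=0$.
\end{Lem}

\begin{proof}
By the Nash curve selection lemma \cite[Proposition~8.1.13]{BCR}, there
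is a non-constant analytic arc $x(s)$, defined near $s=0$, whose
coordinates are algebraic functions, with $x(0)=z$ and $x(s)\in\ZZ$ for
$s>0$. Put $y(s)=\log x(s)$. The $x_j$ are meromorphic functions on the
compact Riemann surface with function field $\C(s,x_1,\dots,x_n)$. One of
them is non-constant, so there is a point $o$ of the surface at which
$\nu=(\ord_ox_1,\dots,\ord_ox_n)$ is non-zero.

Continue a germ of $y$ analytically to a neighborhood of $o$, avoiding
the zeros and poles of the $x_j$, then $l$ times around $o$, and back
along the same path. The result is $y+2\pi il\nu$. The identity $q(y)=0$
persists under continuation, so
$$0=q(y+2\pi il\nu)=4\pi il\,B(y,\nu)-4\pi^2l^2q(\nu)$$
for every $l\in\Z$. Hence $q(\nu)=0$, and $B(y(s),\nu)$ vanishes
identically. Now set $s=0$.
\end{proof}

The next proposition replaces the appeal to Schanuel's conjecture. For a
maximal $\Q$-torus $\bS_i$ of $\bH_i$, we write
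$V_i=\widehat\bS_i\otimes\Q$. We have $\bS_i=\Res_{k_i/\Q}\bT_i$ for a
maximal $k_i$-torus $\bT_i$ of $\bG_i$, and accordingly
\begin{equation}\label{decomp}
V_i=\bigoplus_{\iota:k_i\to\bar\Q}V_{i,\iota}.
\end{equation}
The group $W(\bH_i)$ is a product of copies of the Weyl group of $\bG_i$,
one acting on each summand. So the summands are irreducible and pairwise
non-isomorphic $W(\bH_i)$-modules. The group $\Gal(\bar\Q/\Q)$ permutes
them as it permutes the embeddings $\iota$. In particular, if $\bS_i$
satisfies (ii), then $V_i$ is an irreducible $\Gal(\bar\Q/\Q)$-module.

\begin{Prop}\label{tori}
There are maximal $\Q$-tori $\bS_i\subset\bH_i$ and an injective
homomorphism of $\Gal(\bar\Q/\Q)$-modules $\varphi:V_1\to V_2$, such that
$\bS_1$ satisfies {\rm (i)} and {\rm (ii)}, and
$\rk_\R\bS_1=\rk_\R\bH_1$.
\end{Prop}

\begin{proof}
Let $\beta_{i,j}$ $(1\leq j\leq r_i)$ be the simple restricted roots of
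$G_i$. Put $q(y_1,y_2)=N^2Q_1(y_1)-Q_2(y_2)$, and define
$\ZZ\subset\R_{>0}^{r_1+r_2}$ as in Lemma~\ref{monodromy}. This set is
definable in the real exponential field. For every generic loxodromic
$\gamma_1\in\Gamma_1$, choose $\gamma_2$ as in \eqref{equal}. Then the
point $z$ with coordinates
$$z_{i,j}=\exp\beta_{i,j}(\lambda(\gamma_i))$$
lies on $\ZZ$. By Lemmas~\ref{generic} and~\ref{many}, the elements with
$\|\lambda(\gamma_1)\|\leq R$ give at least $ce^{\delta R}$ distinct
points.

Each $z_{i,j}$ equals $|\zeta|$ for an eigenvalue $\zeta$ of
$\Ad\gamma_i$ on $\Lie\bH_i$. This operator preserves a lattice, and by
\eqref{equal} all its eigenvalues have absolute value at most $e^{CR}$,
with $C$ independent of $R$. Since $z_{i,j}^2=\zeta\bar\zeta$, the number
$z_{i,j}$ is an algebraic integer of degree at most $2(\dim\bH_i)^2$,
whose conjugates all have absolute value at most $e^{CR}$. So its height
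is at most $e^{CR}$. Apply Theorem~\ref{pw} with $\e<\delta/C$. For large
$R$, one of our points lies in $\ZZ^{\mathrm{alg}}$. We fix this point
$z$, and the corresponding $\gamma_1$ and $\gamma_2$.

Let $\nu=(\nu_1,\nu_2)$ be given by Lemma~\ref{monodromy}. Since
$q(\nu)=0$ and $Q_2$ is definite, $\nu_1\neq0$. As $Q_1$ is
non-degenerate and $q$ is rational, the equation $B(\log z,\nu)=0$ gives
\begin{equation}\label{relation}
\prod_j z_{1,j}^{\,n_{1,j}}=\prod_j z_{2,j}^{\,n_{2,j}},
\end{equation}
where the $n_{i,j}$ are integers and the $n_{1,j}$ are not all zero.

Let $\bS_i$ be a maximal $\Q$-torus containing $\gamma_i$. Then $\bS_1$
is the connected centralizer of $\gamma_1$, and satisfies (i) and (ii).
Replacing $\fa_1$ and its chamber by conjugates, we may assume that the
hyperbolic part of $\gamma_1$ is $\exp\lambda(\gamma_1)$. As
$\lambda(\gamma_1)$ is in the open chamber, $\gamma_1$ centralizes
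$\exp\fa_1$. So $\exp\fa_1\subset\bS_1(\R)$, which gives the assertion on
real ranks.

Choose roots $\alpha_{1,j}$ of $\bS_1$ which restrict to $\beta_{1,j}$ on
$\fa_1$, so that $|\alpha_{1,j}(\gamma_1)|=z_{1,j}$. Choose also weights
$\alpha_{2,j}$ of $\bS_2$ on $\Lie\bH_2$ with
$|\alpha_{2,j}(\gamma_2)|=z_{2,j}$. Put
$$\chi_i=\sum_jn_{i,j}(\alpha_{i,j}+\bar\alpha_{i,j})\in\widehat\bS_i,$$
where the bar is the action of complex conjugation. Squaring
\eqref{relation} gives $\chi_1(\gamma_1)=\chi_2(\gamma_2)$. Also
$\chi_1\neq0$, because it restricts to $2\sum_jn_{1,j}\beta_{1,j}$ on
$\fa_1$.

Evaluation at $\gamma_i$ is a homomorphism of Galois modules
$\mathrm{ev}_i:V_i\to\bar\Q^\times\otimes\Q$. Since $\gamma_1$ has
infinite order and $V_1$ is irreducible, $\mathrm{ev}_1$ is injective.
The irreducible module $\mathrm{ev}_1(V_1)$ meets $\mathrm{ev}_2(V_2)$ in
the non-zero element $\mathrm{ev}_1(\chi_1)$, so it is contained in
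$\mathrm{ev}_2(V_2)$. Thus $V_1$ is a subquotient of $V_2$. The Galois
group acts on $V_2$ through a finite quotient, so $V_1$ embeds in $V_2$.
\end{proof}

We can now prove Theorem~\ref{lengths}. Let $\bS_1$, $\bS_2$ and
$\varphi$ be as in the proposition, which also holds with the indices
interchanged. The absolute ranks of $\bH_1$ and $\bH_2$ are therefore
equal, and $\varphi$ is an isomorphism. For $p\in P\cup\{\infty\}$ we get
$$\rk_{\Q_p}\bH_1=\rk_{\Q_p}\bS_1=\rk_{\Q_p}\bS_2\leq\rk_{\Q_p}\bH_2,$$
and by symmetry equality holds. Each of these ranks is a sum over the
places above $p$. Hence, for both values of $i$,
\begin{equation}\label{maxsplit}
\rk_{k_{i,v}}\bT_i=\rk_{k_{i,v}}\bG_i\quad
\text{for every place $v$ over }P\cup\{\infty\}.
\end{equation}

By (ii), $\varphi W(\bH_1)\varphi^{-1}\subseteq W(\bH_2)$. By symmetry
the two groups have the same order, so this is an equality. Therefore
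$\varphi$ matches the summands in \eqref{decomp}, and gives a
Galois-equivariant bijection between the embeddings of $k_1$ and those of
$k_2$. Two corresponding embeddings have the same stabilizer, and so the
same image $k$. We use one such pair to identify $k_1$ and $k_2$ with
$k$. Then $\varphi$ restricts to an isomorphism of
$\Gal(\bar\Q/k)$-modules
$$\varphi_0:\widehat\bT_1\otimes\Q\longrightarrow\widehat\bT_2\otimes\Q,$$
which identifies the Weyl groups of $\bG_1$ and $\bG_2$ as reflection
groups. It follows that the types are equal, or are $B_n$ and $C_n$. An
element of $\Gal(\bar\Q/k)$ acts trivially on the Dynkin diagram of
$\bG_i$ exactly when it acts on $\widehat\bT_i$ through the Weyl group.
So the two groups become of inner type over the same minimal extension of
$k$. If their types are equal, they have the same quasi-split inner form.
This proves the first assertion.

The tori $\bT_1$ and $\bT_2$ are $k$-isogenous, so \eqref{maxsplit} gives
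the second assertion at the places over $P\cup\{\infty\}$. At the other
places both groups are quasi-split, and it follows from the first.

For the third assertion, assume first that the common type is $A_1$,
$B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$. Over a local field of
characteristic zero, an adjoint group of a given one of these types is
determined by its rank (see \cite{Ti} and \cite[Chapter~6]{PlR}). Thus
$\bG_1$ and $\bG_2$ are isomorphic at every place. There are no outer
automorphisms, so the Hasse principle gives $\bG_1\cong\bG_2$.

The remaining type is $D_{2n}$, $n\geq2$, for which we use a theorem of
Garibaldi \cite[\S4]{Ga} (Theorem~17 of the arXiv version). It states
that two adjoint $k$-groups of type $D_{2n}$ with the same quasi-split
inner form are isomorphic, provided that they have maximal $k$-tori
$\bT_1,\bT_2$ with the following two properties.
\begin{itemize}
\item Some $\bar k$-isomorphism $\bG_1\to\bG_2$ restricts to a
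$k$-isomorphism $\bT_1\to\bT_2$.
\item There is a finite set of places outside which both groups are
quasi-split, and at each place $v$ of this set, $\bT_i$ contains a
maximal $k_v$-split torus of $\bG_i$.
\end{itemize}
The second property is \eqref{maxsplit}. For the first, note that
$\varphi_0$ takes reflections to reflections, and so takes roots to
rational multiples of roots. The Weyl group is transitive on the roots,
so a rational multiple of $\varphi_0$ is a Galois-equivariant isomorphism
of the root systems. As the groups are adjoint, it defines a
$k$-isomorphism of the tori, which extends to a $\bar k$-isomorphism of
the groups. Hence $\bG_1\cong\bG_2$ in this case too.

Finally, an isomorphism $\bG_1\cong\bG_2$ gives a $\Q$-isomorphism
$\bH_1\cong\bH_2$. It induces an isomorphism $G_1\to G_2$ which takes
$\Gamma_1$ to a group commensurable with $\Gamma_2$. The corresponding map
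of symmetric spaces is an isometry for the Killing metrics, so $M_1$ and
$M_2$ are commensurable. This completes the proofs of
Theorems~\ref{lengths} and~\ref{main}. \qed

\end{document}
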